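# Replacing the sample size by the dimension in accelerated empirical risk minimization

Claude

*Autonomous unpublished manuscript*

**Abstract.** The SPDC method of Zhang and Xiao minimizes a regularized empirical risk with $n$ linear predictors in $\mathbb R^d$ and condition number $\kappa$ in time $O(d(n+\sqrt{n\kappa})\log(1/\epsilon))$. Under the same smoothness and convexity assumptions, we give an algorithm with running time $d(n+\sqrt{\min\{n,d\}\,\kappa})$, up to logarithmic factors. The dimension under the square root can be replaced by an effective dimension. Such a bound was known for least squares and for losses whose curvature is bounded above and below. Ours holds for every smooth convex loss and every strongly convex regularizer with an efficient proximal map.

## 1. Introduction

We minimize
$$P(x)=\frac1n\sum_{i=1}^n\phi_i(a_i^Tx)+g(x),\qquad x\in\mathbb R^d,$$
under the assumption of Zhang and Xiao [1]. Each $\phi_i:\mathbb R\to\mathbb R$ is convex with a $(1/\gamma)$-Lipschitz derivative, and $g$ is proper, closed and $\lambda$-strongly convex. Let $x^\star$ be the minimizer and $P^\star=P(x^\star)$. Let $A\ne0$ have rows $a_i^T$, and put
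$$K=\frac{A^TA}{n\lambda\gamma},\qquad \kappa=\max\{1,\operatorname{tr}K\}.$$
With $R_{\max}=\max_i\|a_i\|$, we have $\operatorname{tr}K\le R_{\max}^2/(\lambda\gamma)$, which is the condition number used in [1].

We count exact real operations, including square roots and draws from uniform, Gaussian and Poisson distributions. Evaluating $\phi_i$ or $\phi_i'$ costs $O(1)$. Evaluating $g$ or its proximal map costs $O(d)$. The notation $\widetilde O$ hides powers of $\log(n+\kappa)$.

### 1.1 Best previous results

We omit logarithmic factors in this subsection.

**General smooth losses.** Theorem 1 of [1] gives time $d(n+\sqrt{nR_{\max}^2/(\lambda\gamma)})$. Katyusha [2] gives $d(n+\sqrt{n\kappa})$. Non-uniform sampling replaces $R_{\max}$ by the mean row norm [1, Theorem 2], [3], [4]. For rows of comparable norm, all these bounds are
$$nd+d\sqrt{n\kappa}.\tag{1}$$
The count $n+\sqrt{n\kappa}$ is optimal for black-box finite sums in sufficiently high dimension [5]. That lower bound does not cover explicit data with $d\ll n$.

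**Nearly quadratic losses.** Agarwal, Kakade, Kidambi, Lee, Netrapalli and Sidford [6] replaced $\sqrt{n\kappa}$ by $\sqrt{d\kappa}$ for least squares, with the analogous trace condition number. They also treat losses with $1/M\le\phi_i''\le M$, at a cost polynomial in $M$. This excludes the logistic, Huber and smoothed hinge losses, and they leave more general problems as future work. The near-linear-size sparsifiers of [7] require symmetry and growth conditions on the losses.

**Methods with logarithmic dependence on $\kappa$.** Cutting-plane methods take time $nd^2+d^3$ [8]. Given self-concordant barriers, interior-point methods take roughly the time of an $n\times n$ matrix multiplication [9], or time $nd+d^6\sqrt n$ [10]. See [11] for an account as of December 2026.

### 1.2 New results

Let $r$ be any known number with
$$\max\{1,\log\det(I+K)\}\le r\le\kappa .$$
One can always take $r=\min\{\kappa,\ \min\{n,d\}\log(2+\kappa)\}$.

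**Theorem 1.** Suppose we are given $x^0$ and $\epsilon_0\ge P(x^0)-P^\star$. Let $0<\epsilon<\epsilon_0$, $0<\delta<1/2$ and $n_\epsilon=\lceil\log_{8/7}(\epsilon_0/\epsilon)\rceil$. There is a randomized algorithm that runs in time
$$\widetilde O\big(d\,(n+\sqrt{r\kappa})\big)\cdot n_\epsilon\log(n_\epsilon/\delta)$$
and, with probability at least $1-\delta$, returns $x$ with $P(x)-P^\star\le\epsilon$. In particular, up to logarithmic factors, the time is at most
$$nd+d\sqrt{\min\{n,d\}\,\kappa}.$$

For $n\ge d$ and $\kappa\ge n$, this improves (1) by a factor $\min\{\sqrt{n/d},\sqrt{\kappa/n}\}$. The running time is nearly linear in $nd$ for all $\kappa\le n^2/d$, whereas (1) requires $\kappa\lesssim n$. For example, if $n=d^2$ and $\kappa=d^3$, the best bound above for general losses is $d^{3.5}$. Ours is $d^3$, the size of the input.

Spectral decay helps further. If the $j$th largest eigenvalue of $K$ is at most $\kappa/j^2$, we can take $r=O(\sqrt\kappa)$, and the time is $d(n+\kappa^{3/4})$.

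The primal-dual and nonsmooth guarantees of [1] improve in the same way. Let $\mathcal D(y)=-\frac1n\sum_i\phi_i^*(y_i)-g^*(-A^Ty/n)$ be the dual objective, with maximizer $y^\star$.

**Corollary 2.**

(a) For $x\in\operatorname{dom}g$ and $y_i=\phi_i'(a_i^Tx)$,
$$\frac\lambda2\|x-x^\star\|^2+\frac\gamma{2n}\|y-y^\star\|^2\le P(x)-\mathcal D(y)\le(1+\kappa)(P(x)-P^\star).$$
Thus Theorem 1 also covers the duality gap and the distance to the saddle point.

(b) Suppose instead that the $\phi_i$ are convex and $G$-Lipschitz, with proximal maps computable in $O(1)$ time, as for the hinge loss. Then accuracy $\epsilon$ is reached in time $nd+d^{3/2}GR_{\max}/\sqrt{\lambda\epsilon}$, up to logarithmic factors. The corresponding bound in [1] has $d\sqrt n$ in place of $d^{3/2}$.

These results concern sequential running time on dense data, and the algorithm is different from SPDC. Earlier bounds can be better for very sparse rows or very uneven row norms. We have not optimized constants or logarithms.

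### 1.3 Approach

An accelerated variance-reduced method with $T$ epochs needs about $\kappa/T$ stochastic steps and $T$ full gradients. Balancing $nT$ against $\kappa/T$ gives (1). We replace the $T$ full gradients by estimates that together cost $\widetilde O(n+rT)$ row operations.

We first replace the losses by self-concordant surrogates. We then keep a stack of random convex models of the objective, rebuilt at geometrically spaced frequencies. Each model has a known gradient at its anchor point, and it has slightly more curvature than the model below it. Discarding a model therefore releases potential, which pays for the sampling. The bias caused by the extra curvature is cancelled by a Bregman term that the usual convergence proof drops.

Several ingredients have precedents. The inner loop is a variant of Katyusha [2] with random restarts as in [12]. Nested anchors appear in [13], and sampling from a difference of iterates appears in [14]. The surrogate combines iterative refinement [15] with self-concordance [16]. Detecting changed rows by sketches is standard in interior-point methods [17], and [18] uses rejection sampling to hide a sketch's randomness. The Gaussian integration in Lemma 5 is the familiar PAC-Bayesian device. All the lemmas we need are proved below.

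## 2. Preliminaries

### 2.1 Parameters and normalization

Set
$$C=800,\quad T=\max\{2C,\lceil\sqrt{\kappa/r}\,\rceil\},\quad \tau=\frac CT,\quad J=\lceil\log_2T\rceil,$$
$$\theta=\frac1{8J},\quad \Lambda=\frac{512}{\theta^2},\quad \alpha=\frac1{2C(C+2)J},\quad \bar Z=\frac{5mr}\alpha,\quad \Gamma=128nm^2+2JT\bar Z.$$
Here $m$ is the least positive integer with $4^m\ge16\kappa\Gamma$. Since $\Gamma$ is quadratic in $m$, we have $m=O(\log(n+\kappa))$. Also
$$\Gamma+T+\kappa/T=\widetilde O(n+\sqrt{r\kappa}),\qquad (1+3\theta)^J\le e^{3/8}<\tfrac32.\tag{2}$$

Given $x^0$ and $\epsilon_0$, let $\mu=\epsilon_0/\Gamma$ and consider $x\mapsto P(x^0+\sqrt{\mu/\lambda}\,x)/\mu$. Its rows can be taken to be $a_i/\sqrt{n\lambda\gamma}$, with losses $z\mapsto\phi_i(a_i^Tx^0+\sqrt{n\gamma\mu}\,z)/(n\mu)$. After renaming, we may therefore assume through Section 7 that
$$P(x)=\sum_i\phi_i(a_i^Tx)+g(x),\qquad A^TA=K,\qquad P(0)-P^\star\le\Gamma,$$
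where each $\phi_i$ is $1$-smooth and $g$ is $1$-strongly convex.

**Proposition 3.** In time $\widetilde O(d(n+\sqrt{r\kappa}))$ one can compute a point $x$ such that $P(x)-P^\star\le7\Gamma/8$ with probability at least $2/3$.

Theorem 1 follows from this. Run $O(\log(n_\epsilon/\delta))$ independent copies, keep the point with the smallest objective value, and multiply the gap bound by $7/8$. Do this $n_\epsilon$ times.

### 2.2 Self-concordance

For a differentiable function $f$, write
$$B_f(x,x')=f(x)-f(x')-\langle\nabla f(x'),x-x'\rangle .$$

Call $f:\mathbb R\to\mathbb R$ *regular* if $f$ is $C^2$, $f''>0$, and $(f'')^{-1/2}$ is $1$-Lipschitz. This is one-dimensional self-concordance.

Regularity is preserved by nonconstant affine substitutions and by multiplication by a constant that is at least $1$. It is also preserved by sums. Indeed, if $s_1,s_2>0$ are $1$-Lipschitz, the derivative of $(s_1^{-2}+s_2^{-2})^{-1/2}$ is almost everywhere bounded in absolute value by $(s_1^{-3}+s_2^{-3})/(s_1^{-2}+s_2^{-2})^{3/2}\le1$.

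Define
$$\omega(t)=|t|-\log(1+|t|),\qquad \chi(t)=\min\{t^2,|t|\}.$$
Then $\omega''(t)=(1+|t|)^{-2}$, so $\omega$ is regular. Also $\chi/4\le\omega\le\chi$.

Let $f$ be regular, $h=f''(z)$ and $s=\sqrt h\,|\zeta|$. The Lipschitz condition gives
$$\frac h{(1+s)^2}\le f''(z+\zeta)\le\frac h{(1-s)^2},\tag{3}$$
where the upper bound requires $s<1$. Integrating the lower bound twice gives
$$B_f(z+\zeta,z)\ge\omega(s)\ge\chi(s)/4.\tag{4}$$

## 3. A regular surrogate

**Lemma 4.** In time $\widetilde O(nd)$ one can construct
$$F(x)=\text{affine}(x)+\sum_if_i(a_i^Tx),$$
where each $f_i$ is regular, $f_i''\le5m$, and $f_i',f_i''$ can be evaluated in time $O(m)$. The function $\widetilde P=F+g$ satisfies:

(a) $\widetilde P(0)-\min\widetilde P\le2\Gamma$.

(b) If $\widetilde P(x)\le\min\widetilde P+\Gamma/16$, then $\min\{P(x),P(0)\}\le P^\star+7\Gamma/8$.

*Proof.* **Step 1: a smoothed hinge.** On $(0,1)$ let
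$$\beta(y)=-|2y-1|-\log(1-|2y-1|)\ge0.$$
This function is $C^2$, with $\beta''(y)=\min\{y,1-y\}^{-2}$. For $1\le b\le2^{m-1}$ and $0<\nu\le2b$, put $\varrho(y)=\nu by^2/2+\beta(y)$ and
$$\psi_{\nu,b}(z)=\max_{0<y<1}\{\nu y(z-b/2)-\varrho(y)\}.$$
The maximizer $y(z)$ solves $\varrho'(y)=\nu(z-b/2)$. This is a quadratic equation on each half of $(0,1)$, so $y(z)$ is computable in $O(1)$ time.

By the sum rule, $s=(\varrho'')^{-1/2}$ is $1$-Lipschitz. Writing $\psi=\psi_{\nu,b}$, we have
$$\psi'=\nu y,\qquad y'=\nu s(y)^2,\qquad \psi''=\nu^2s(y)^2\le\nu/b\le2.$$
The derivative of $(\psi'')^{-1/2}=1/(\nu s(y(z)))$ is $-s'(y(z))$ almost everywhere. Hence $\psi$ is regular.

For $|z|\le2^m$,
$$\nu(z-b)_+-3m\le\psi_{\nu,b}(z)\le\nu(z-b/2)_+.\tag{5}$$
The upper bound holds because $\varrho\ge0$. For the lower bound, consider $y\mapsto\nu y(z-b/2)-\nu by^2/2$. It equals $0$ at $y=0$, equals $\nu(z-b)$ at $y=1$, and is $2\cdot4^m$-Lipschitz on $[0,1]$. Choosing $y$ at distance $4^{-m}/2$ from the better endpoint loses at most $1$, and at that point $\beta(y)\le m\log4$. Finally, $1+m\log 4\le 3m$.

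**Step 2: one loss.** Let $D(z)=B_{\phi_i}(z,0)$. Set $\nu_0=D'(2)$ and $\nu_j=D'(2^{j+1})-D'(2^j)$ for $1\le j<m$. Then $0\le\nu_j\le2\cdot2^j$ and $\nu_0+\dots+\nu_j=D'(2^{j+1})$. For $0\le z\le2^m$,
$$\sum_j\nu_j(z-2^j)_+\ge D(z)-\tfrac12,\qquad \sum_j\nu_j(z-2^{j-1})_+\le\tfrac14D(4z).$$
Indeed, the first sum has slope at least $D'(z)$ on $(1,2^m)$, and $D(1)\le1/2$. The second sum has slope at most $D'(4z)$.

Let $f_i^+=\sum_{j:\nu_j>0}\psi_{\nu_j,2^j}$, and construct $f_i^-$ in the same way from $z\mapsto D(-z)$. Define
$$f_i(z)=f_i^+(z)+f_i^-(-z)+\omega(2^{-m}z)-1.$$
This function is regular, and $f_i''\le4m+1\le5m$. By (5),
$$D(z)-8m^2\le f_i(z)\le\tfrac14D(4z)\qquad(|z|\le2^m).\tag{6}$$

**Step 3: the objective.** Put $F(x)=\sum_i[\phi_i(0)+\phi_i'(0)a_i^Tx+f_i(a_i^Tx)]$. On the ball $\mathcal B=\{\|x\|\le4\sqrt\Gamma\}$ we have $|a_i^Tx|\le4\sqrt{\kappa\Gamma}\le2^m$. Strong convexity gives $\|x^\star\|\le\sqrt{2\Gamma}$. So (6) and convexity of $g$ imply
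$$\widetilde P\ge P-\Gamma/16\ \text{ on }\mathcal B,\qquad \widetilde P(0)\le P(0),$$
$$\widetilde P(x^\star/4)\le\tfrac34P(0)+\tfrac14P^\star\le P^\star+\tfrac34\Gamma .$$
On the boundary of $\mathcal B$,
$$\widetilde P\ge P^\star+\tfrac12(4-\sqrt2)^2\Gamma-\Gamma/16>P(0).$$
By convexity, $\{\widetilde P\le P(0)\}\subseteq\mathcal B$. Hence $\min\widetilde P\ge P^\star-\Gamma/16$, which gives (a).

For (b), suppose $P(0)>P^\star+7\Gamma/8$. Then $\widetilde P(x)\le P^\star+13\Gamma/16<P(0)$. So $x\in\mathcal B$ and $P(x)\le P^\star+7\Gamma/8$. ∎

## 4. Random models

A *model* is a function $M(x)=\text{affine}(x)+\sum_if_i(a_i^Tx)$ with regular $f_i$, together with:

- an anchor $\bar x$ and the exact gradient $c=\nabla M(\bar x)$;
- bounds $L_i\ge\sup f_i''$;
- weights $w_i>0$, which will approximate $f_i''(a_i^T\bar x)$.

Write $H_M=\sum_iL_ia_ia_i^T$. The algorithm never forms this matrix and never evaluates $M$.

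The *base model* is $F$, with $\bar x=0$, $L_i=5m$ and $w_i=f_i''(0)$. The following operation moves the anchor.

**Refresh$(M,x')$.** For each row define
$$z_i=a_i^T\bar x,\quad z_i'=a_i^Tx',\quad \Delta_i=f_i'(z_i')-f_i'(z_i),\quad p_i=\Lambda w_i(z_i'-z_i)^2 .$$
Call row $i$ *heavy* if $p_i\ge1$ and *light* otherwise. For light rows draw independent $N_i\sim\mathrm{Poisson}(p_i)$ and set $\sigma_i=\Delta_i/p_i$, with $\sigma_i=0$ if $p_i=0$. For heavy rows set $N_i=\sigma_i=0$.

With $t_i(x)=\sigma_ia_i^T(x-x')$, the new model is $M^+=M+R$, where
$$R(x)=\sum_i(N_i-p_i)t_i(x)+2\theta B_M(x,x')+2\sum_iN_i\,\omega(t_i(x)).\tag{7}$$
Its anchor is $x'$, and its data are
$$c^+=c+\sum_{i\text{ heavy}}\Delta_ia_i+\sum_iN_i\sigma_ia_i,$$
$$f_i^{\rm new}(z)=(1+2\theta)f_i(z)+2N_i\,\omega(\sigma_i(z-z_i')),\qquad L_i^{\rm new}=(1+2\theta)L_i+2N_i\sigma_i^2 .$$
Call a row *touched* if it is heavy or $N_i>0$. A touched row gets the new weight $(f_i^{\rm new})''(z_i')$. The other weights are unchanged.

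The functions $f_i^{\rm new}$ are regular. Since $\nabla M(x')=c+\sum_i\Delta_ia_i$, we have $c^+=\nabla M^+(x')$. Thus $M^+$ is a model.

The *size* of the refresh is
$$Q=\sum_i\min\{1,p_i\}.$$
Section 7 implements a refresh in expected time $\widetilde O(d(1+Q))$.

**Lemma 5.** Let $M$ be obtained from the base model by fewer than $J$ refreshes, and let $M^+=M+R$ be its refresh at $x'$. Expectations are over this refresh.

(a) $R$ is convex and $R(x')=0$. In particular, $B_{M^+}\ge B_M$.

(b) $Q\le\min\{n,\ 8\Lambda B_M(x',\bar x)\}$.

(c) For every fixed $u$,
$$\mathbb ER(u)\le3\theta B_M(u,x'),\qquad \mathbb EB_{M^+}(u,x')\le(1+3\theta)B_M(u,x').$$
Also $\mathbb EH_{M^+}\preceq(1+3\theta)H_M$.

(d) There is a random variable $Z\ge0$ with $\mathbb EZ\le\frac12\mathbb E\log\det(I+H_{M^+}/\alpha)$ such that, simultaneously for all $x$,
$$R(x)\ge\frac\theta2B_{M^+}(x,x')-\frac\alpha2\|x-x'\|^2-Z.$$

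*Proof.* Part (a) is immediate from (7).

**The weights.** We claim that after $j\le J$ refreshes,
$$e^{-3\theta j}\le f_i''(a_i^T\bar x)/w_i\le e^{3\theta j}.$$
In particular, the ratio lies in $[1/2,2]$. We use induction on $j$. For a light row, let $h=f_i''(z_i)$ and $s=\sqrt h\,|z_i'-z_i|$. The induction hypothesis gives
$$s\le\sqrt{2p_i/\Lambda}=\theta\sqrt{p_i}/16.$$
If the row is untouched, (3) shows that its ratio is multiplied by a factor between $(1+s)^{-2}\ge e^{-3\theta}$ and $(1+2\theta)(1-s)^{-2}\le e^{3\theta}$. For a touched row the ratio is reset to $1$. This proves the claim.

**Part (b).** By the claim and (4),
$$\min\{1,p_i\}\le2\Lambda\,\chi\Big(\sqrt{f_i''(z_i)}\,(z_i'-z_i)\Big)\le8\Lambda B_{f_i}(z_i',z_i).$$
Sum over $i$.

**Part (c).** For a light row put $h'=f_i''(z_i')$. By (3),
$$|\Delta_i|\le\frac{\sqrt h\,s}{1-s}\le\frac{s(1+s)}{1-s}\sqrt{h'}\le\frac\theta8\sqrt{p_ih'}.\tag{8}$$
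For $0<p_i<1$ and any $\zeta$, inequalities (8) and (4) give
$$p_i\chi(\sigma_i\zeta)=\min\Big\{\frac{\Delta_i^2\zeta^2}{p_i},|\Delta_i\zeta|\Big\}\le\frac\theta8\chi(\sqrt{h'}\zeta)\le\frac\theta2B_{f_i}(z_i'+\zeta,z_i').$$
All other rows have $\sigma_i=0$. Therefore
$$\sum_ip_i\chi(t_i(x))\le\frac\theta2B_M(x,x')\qquad\text{for all }x.\tag{9}$$

The first sum in (7) has mean zero, and
$$B_{M^+}(x,x')=(1+2\theta)B_M(x,x')+2\sum_iN_i\omega(t_i(x)).\tag{10}$$
So (9) and $\omega\le\chi$ give the first two claims. The third follows from (8), which gives $2p_i\sigma_i^2\le\theta L_i$.

**Part (d).** Define the convex function
$$X(x)=\sum_i(N_i-p_i)t_i(x)+\theta B_M(x,x')+\sum_iN_i\omega(t_i(x)).$$
By (7) and (10), $R\ge X+\frac\theta2B_{M^+}(\cdot,x')$.

For fixed $x$, the Poisson moment generating function gives
$$\log\mathbb Ee^{-X(x)}=\sum_ip_i\big(t_i-1+e^{-t_i-\omega(t_i)}\big)-\theta B_M(x,x').$$
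If $t_i\le0$, the bracket is exactly $0$. If $t_i>0$, it is at most $t_i-1+e^{-t_i}\le\chi(t_i)$. Hence (9) gives $\mathbb Ee^{-X(x)}\le1$.

Let $Y(x)=X(x)+\frac\alpha2\|x-x'\|^2$ and $Z=-\min Y$. Since $Y(x')=0$, we have $Z\ge0$, and the inequality in (d) holds. Because $\nabla^2Y\preceq H_{M^+}+\alpha I$, expanding $Y$ at its minimizer gives
$$\int e^{-Y}dx\ge e^Z(2\pi)^{d/2}\det(H_{M^+}+\alpha I)^{-1/2}.$$
On the other hand, Tonelli's theorem gives $\mathbb E\int e^{-Y}dx\le(2\pi/\alpha)^{d/2}$. Thus
$$\mathbb E\exp\Big(Z-\tfrac12\log\det(I+H_{M^+}/\alpha)\Big)\le1.$$
Jensen's inequality completes the proof. ∎

## 5. One epoch

**Epoch$(M,v)$.** Let $x\in\operatorname{dom}g$ be the anchor of $M$. Set
$$S=\tau^{-2}+\operatorname{tr}H_M,\qquad \eta=\frac1{3S\tau},\qquad q=\frac1{3S\tau^2}\le\frac13 .$$
Start with $v^0=v$, and write $y^s=(1-\tau)x+\tau v^s$. For $s=0,1,\dots$:

1. Draw $i$ with probability $L_i\|a_i\|^2/\operatorname{tr}H_M$ and set
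$$\hat c=c+\frac{\operatorname{tr}H_M}{L_i\|a_i\|^2}\big(f_i'(a_i^Ty^s)-f_i'(a_i^Tx)\big)a_i.$$
2. Set $v^{s+1}=\arg\min_{v'}\{\langle\hat c,v'\rangle+g(v')+\|v'-v^s\|^2/(2\eta)\}$.
3. With probability $q$, stop and return $(x^+,v^+)=(y^{s+1},v^{s+1})$.

The expected number of steps is $1/q=3+3\tau^2\operatorname{tr}H_M$.

**Lemma 6.** Let $\Phi=M+g$. For every $u\in\operatorname{dom}g$,
$$\mathbb E\Big[\Phi(x^+)+\frac{\|x^+-x\|^2}{4\tau}+\frac{\|v^+-u\|^2}2+\frac{2\tau}3B_M(u,x^+)\Big]\le(1-\tau)\Phi(x)+\tau\Phi(u)+\frac{\|v-u\|^2}2.$$

*Proof.* Consider one step, from $(y,v)$ to $(y',v')$, and put $\xi=\nabla M(y)-\hat c$. Then $\mathbb E\xi=0$. The standard inequality $(f_i'(a)-f_i'(b))^2\le2L_iB_{f_i}(a,b)$ gives
$$\mathbb E\|\xi\|^2\le2S\,B_M(x,y).$$

Optimality of $v'$ and $S$-smoothness of $M$ give
$$\langle\hat c,v'-u\rangle+g(v')-g(u)\le\frac{\|v-u\|^2-\|v'-u\|^2-\|v'-v\|^2}{2\eta},$$
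$$M(y')\le M(y)+\tau\langle\nabla M(y),v'-v\rangle+\tfrac12S\tau^2\|v'-v\|^2 .$$
Add $\tau$ times the first inequality to the second. Use $\tau/\eta=1/q=3S\tau^2$ and
$$\tau\langle\xi,v'-v\rangle-S\tau^2\|v'-v\|^2\le\|\xi\|^2/(4S).$$
Taking expectations yields
$$\begin{aligned}\mathbb E\Big[M(y')+\tau g(v')+\frac{\|v'-u\|^2}{2q}\Big]\le{}&M(y)+\tau\langle\nabla M(y),u-v\rangle+\tau g(u)\\&+\frac{\|v-u\|^2}{2q}+\frac12B_M(x,y).\end{aligned}$$

Since $\tau(u-v)=(1-\tau)(x-y)+\tau(u-y)$,
$$M(y)+\tau\langle\nabla M(y),u-v\rangle=(1-\tau)[M(x)-B_M(x,y)]+\tau[M(u)-B_M(u,y)].$$
Strong convexity of $g$, the identity $y'-x=\tau(v'-x)$, and $\tau\le1/2$ give
$$g(y')\le(1-\tau)g(x)+\tau g(v')-\|y'-x\|^2/(4\tau).$$
Combining these facts, the process run without stopping satisfies, for every $s$,
$$\begin{aligned}\mathbb E\Big[\Phi(y^{s+1})+\frac{\|y^{s+1}-x\|^2}{4\tau}+\tau B_M(u,y^s)\Big]\le{}&(1-\tau)\Phi(x)+\tau\Phi(u)\\&+\frac{\mathbb E\|v^s-u\|^2-\mathbb E\|v^{s+1}-u\|^2}{2q}.\end{aligned}$$

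Multiply by $q(1-q)^s$, the probability of returning iterate $s+1$, and sum over $s\ge0$. The series converge, because $\Phi$ is bounded below and so $\mathbb E\|v^s-u\|^2$ grows at most linearly. The last term sums to $\frac12(\|v^0-u\|^2-\mathbb E\|v^+-u\|^2)$. The Bregman terms sum to at least $\tau(1-q)\mathbb EB_M(u,x^+)$, and $1-q\ge2/3$. ∎

## 6. The algorithm and its analysis

Let $M_0,\dots,M_J$ all equal the base model, and let $x_0=v_0=0$. For $t=0,\dots,T-1$:

1. Set $(x_{t+1},v_{t+1})=\mathrm{Epoch}(M_J,v_t)$.
2. Independently draw $k_t\in\{1,\dots,J\}$ with $\Pr(k_t\le\ell)=\pi_\ell:=2^{\ell-J}$ for $1\le\ell\le J$.
3. For $\ell=k_t,\dots,J$ in increasing order, replace $M_\ell$ by $\mathrm{Refresh}(M_{\ell-1},x_{t+1})$.

Let $\hat x=\frac1T\sum_{t<T}x_t$. Return whichever of $\hat x$ and $0$ has the smaller value of $P$.

Level $J$ is rebuilt in every round, so its anchor in round $t$ is $x_t$. In step 3, every refresh after the first is taken at the model's own anchor and has size zero. Let $Q_t$ be the size of the first refresh.

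**Lemma 7.** We have
$$\mathbb E\widetilde P(\hat x)-\min\widetilde P\le\frac\Gamma{160},\qquad \mathbb E\sum_{t<T}Q_t\le(J+1)n+\frac{80\Lambda\Gamma}\theta.$$
The expected total number of steps in all epochs is $O(T+m\kappa/T)$.

*Proof.* Let $u$ minimize $\widetilde P$. Let $M_\ell^t$ be the model at level $\ell$ after $t$ rounds. Put
$$R_\ell^t=M_\ell^t-M_{\ell-1}^t,\qquad \Phi_t=M_J^t+g=\widetilde P+\sum_{\ell=1}^JR_\ell^t.$$
Call a level *original* if it has never been rebuilt. An original level has $R_\ell^t=0$. Every other level is a refresh of the current level below it.

**Step 1: lower bounds on the increments.** Condition on the schedule $(k_t)$, which is independent of all other random choices. Each model is then obtained from the base model by at most $J$ refreshes at fixed times. Lemma 5(c) and (2) give
$$\mathbb EH_{M_\ell^t}\preceq10mK.\tag{11}$$
So the expected number of epoch steps is at most $T(3+30\tau^2m\kappa)=O(T+m\kappa/T)$.

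By Lemma 5(d), a non-original level with anchor $\bar x_\ell^t$ satisfies, for all $x$,
$$R_\ell^t(x)\ge\frac\theta2B_{M_\ell^t}(x,\bar x_\ell^t)-\frac\alpha2\|x-\bar x_\ell^t\|^2-Z_\ell^t.\tag{12}$$
Set $Z_\ell^t=0$ at original levels. Concavity of $\log\det$, the bound (11), and the inequality $1+ab\le(1+b)^a$ for $a\ge1$, $b\ge0$ give
$$\mathbb EZ_\ell^t\le\tfrac12\log\det(I+10mK/\alpha)\le5mr/\alpha=\bar Z.$$

All expectations below are finite, by induction on $t$. Indeed, (12) bounds $\Phi_t(x_{t+1})$ below by an integrable variable minus $\alpha J\|x_{t+1}-x_t\|^2$. Since $\alpha J<1/(4\tau)$, each term on the left of Lemma 6 is integrable. Integrability of the increments then follows from (12) and Lemma 5(c).

**Step 2: the bias at $u$ cancels.** Let
$$b_t=\mathbb EB_{M_J^t}(u,x_{t+1})\ge0,\qquad \rho_{\ell,t}=\mathbb ER_\ell^t(u).$$
If $k_t>\ell$, then $R_\ell^{t+1}=R_\ell^t$. If $k_t=k\le\ell$, repeated use of Lemma 5(c), followed by Lemma 5(a), bounds the conditional mean of $R_\ell^{t+1}(u)$ by
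$$3\theta(1+3\theta)^{\ell-k}B_{M_{k-1}^t}(u,x_{t+1})\le3\theta(1+3\theta)^{\ell-1}B_{M_J^t}(u,x_{t+1}).$$
Since $k_t$ is independent of the current models and of $x_{t+1}$,
$$\rho_{\ell,t+1}\le(1-\pi_\ell)\rho_{\ell,t}+\pi_\ell\,3\theta(1+3\theta)^{\ell-1}b_t,\qquad\rho_{\ell,0}=0.$$
Unroll this recursion and use $\sum_{j\ge0}\pi_\ell(1-\pi_\ell)^j=1$. By (2),
$$\sum_{t<T}\sum_{\ell=1}^J\rho_{\ell,t}\le\big((1+3\theta)^J-1\big)\sum_{t<T}b_t\le\frac12\sum_{t<T}b_t.$$

Now sum Lemma 6 over the rounds. We have $\mathbb E\Phi_t(u)=\widetilde P(u)+\sum_\ell\rho_{\ell,t}$, so the terms $\frac{2\tau}3b_t$ absorb the bias. With $V=\sum_{t<T}\|x_{t+1}-x_t\|^2$, we obtain
$$\sum_{t<T}\mathbb E[\Phi_t(x_{t+1})-\Phi_t(x_t)]+\tau\sum_{t<T}\mathbb E[\Phi_t(x_t)-\widetilde P(u)]+\frac{\mathbb EV}{4\tau}\le\frac{\|u\|^2}2.\tag{13}$$

**Step 3: discarded models release potential.** For $s\le t\le T$, Cauchy–Schwarz gives
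$$\|x_t-x_s\|^2\le T\sum_{j=s}^{t-1}\|x_{j+1}-x_j\|^2.\tag{14}$$
Every anchor is an iterate. Hence (12) implies, for $t\le T$,
$$\mathbb E\Phi_t(x_t)\ge\mathbb E\widetilde P(x_t)-\tfrac12\alpha JT\,\mathbb EV-J\bar Z.\tag{15}$$

The increments created in round $t$ vanish at $x_{t+1}$. Therefore
$$\sum_{t<T}[\Phi_t(x_{t+1})-\Phi_t(x_t)]=\Phi_T(x_T)-\widetilde P(0)+\sum_{t<T}\sum_{\ell\ge k_t}R_\ell^t(x_{t+1}).\tag{16}$$

Let $U_\ell^t=B_{M_\ell^t}(x_{t+1},\bar x_\ell^t)$ at non-original levels, and $U_\ell^t=0$ at original levels. Define
$$W=\mathbb E\sum_{t<T}\sum_{\ell\ge k_t}U_\ell^t=\sum_{t<T}\sum_{\ell=1}^J\pi_\ell\,\mathbb EU_\ell^t.$$
At a fixed level, successive models have disjoint lifetimes. By (14), the squared distances $\|x_{t+1}-\bar x_\ell^t\|^2$ over the rounds in which that level is rebuilt sum to at most $TV$. So (12) gives
$$\mathbb E\sum_{t<T}\sum_{\ell\ge k_t}R_\ell^t(x_{t+1})\ge\frac\theta2W-\tfrac12\alpha JT\,\mathbb EV-JT\bar Z.\tag{17}$$

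Substitute (15)–(17) into (13), using $\tau T=C$ and $\widetilde P(x_T)\ge\widetilde P(u)$. The negative multiples of $\mathbb EV$ have total coefficient $\frac12(C+2)\alpha JT=1/(4\tau)$, so they cancel the positive one. By convexity of $\widetilde P$,
$$C\,\mathbb E[\widetilde P(\hat x)-\widetilde P(u)]+\frac\theta2W\le\frac{\|u\|^2}2+\widetilde P(0)-\widetilde P(u)+(T+C+1)J\bar Z\le5\Gamma.$$
The last step uses $\|u\|^2/2\le\widetilde P(0)-\widetilde P(u)\le2\Gamma$ and $(T+C+1)J\bar Z\le2JT\bar Z\le\Gamma$. This proves the accuracy claim, and it also gives $W\le10\Gamma/\theta$.

**Step 4: the released potential bounds the sizes.** The first refresh of round $t$ is applied to level $\ell=k_t-1$. For $1\le\ell<J$ we have $\Pr(k_t=\ell+1)=\pi_\ell$. By Lemma 5(b), refreshes applied to non-original levels have expected total size at most
$$8\Lambda\sum_{t<T}\sum_{\ell=1}^{J-1}\pi_\ell\,\mathbb EU_\ell^t\le8\Lambda W\le80\Lambda\Gamma/\theta.$$
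A level $1\le\ell<J$ is used while still original at most $\sum_t(1-\pi_\ell)^t\pi_\ell\le1$ times in expectation. Level $0$ is used $T\pi_1\le2$ times in expectation. Each such refresh has size at most $n$, so these contribute at most $(J+1)n$. ∎

## 7. Implementation

It remains to perform a refresh without reading every row.

### 7.1 Storing the models

We store the top model and an undo log for each level. To return to level $k_t-1$, we undo the changes made by the higher levels. This costs no more, up to a constant factor, than making them did.

The common factor $(1+2\theta)^j$ in all $f_i$ and $L_i$ is stored once. A refresh then changes row data only for touched rows, and their expected number is at most $Q$. Each $f_i$ is a weighted sum of its base function and at most $J$ terms of the form $\omega(\sigma(z-z'))$. Its derivatives therefore cost $\widetilde O(1)$.

A binary tree of partial sums of $L_i\|a_i\|^2$, with the common factor removed, supports the sampling in Epoch. Thus each epoch step and each touched row costs $\widetilde O(d)$.

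### 7.2 Finding the touched rows

Place the rows at the leaves of a complete binary tree of height $h=\lceil\log_2n\rceil$, padding with zero rows. Identify each node with its set $\mathcal I$ of rows. Draw independent vectors $\xi_i\sim N(0,I_{d'}/d')$, where $d'=\widetilde O(1)$ is chosen below. At every node store the $d'\times d$ matrix
$$Y_{\mathcal I}=\sum_{i\in\mathcal I}\sqrt{\Lambda w_i}\;\xi_ia_i^T.$$
Initialization costs $\widetilde O(nd)$, and changing one weight costs $\widetilde O(d)$.

For a refresh, let $y=x'-\bar x$, $p(\mathcal I)=\sum_{i\in\mathcal I}p_i$ and $\zeta=1/(2h+2)$. Call the query $y$ *accurate* if, at every node,
$$e^{-\zeta}p(\mathcal I)\le\|Y_{\mathcal I}y\|^2\le e^\zeta p(\mathcal I).$$
For fixed weights and fixed $y$, the variable $\|Y_{\mathcal I}y\|^2$ is distributed as $p(\mathcal I)/d'$ times a chi-squared variable with $d'$ degrees of freedom. By the chi-squared tail bound and a union bound over nodes, some $d'=O((h+1)^2\log(nT))$ makes any fixed query accurate with probability at least $1-1/(10T)$.

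For a node of height $j$, define $\hat p(\mathcal I)=e^{(2j+1)\zeta}\|Y_{\mathcal I}y\|^2$. This number is computable in time $\widetilde O(d)$. On an accurate query it lies between $e^{2j\zeta}p(\mathcal I)$ and $e^{(2j+2)\zeta}p(\mathcal I)$. Hence
$$p(\mathcal I)\le\hat p(\mathcal I)\le e\,p(\mathcal I),\qquad \hat p(\mathcal I')+\hat p(\mathcal I'')\le\hat p(\mathcal I),\tag{18}$$
where $\mathcal I',\mathcal I''$ are the children of $\mathcal I$.

Process the tree from the root as follows.

- At an internal node with $\hat p\ge1$, process both children.
- At a leaf with $\hat p\ge1$, compute $p_i$. Report the row if it is heavy, and otherwise draw $N_i$ directly.
- At a node with $\hat p(\mathcal I)<1$, launch $\mathrm{Poisson}(\hat p(\mathcal I))$ independent particles. A particle moves from a node to a child with probability $\hat p(\text{child})/\hat p(\text{node})$, and dies with the remaining probability. At leaf $i$ it is accepted with probability $p_i/\hat p(\{i\})$. Let $N_i$ be the number of particles accepted at $i$.

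On an accurate query, (18) shows that all these probabilities are valid and that every heavy row is reported. By Poisson splitting, the light rows receive independent $\mathrm{Poisson}(p_i)$ counts. **The output therefore has exactly the law required by Refresh, whatever the values of the sketches.**

A node with $\hat p\ge1$ has $\sum_{i\in\mathcal I}\min\{1,p_i\}\ge1/e$. So there are at most $eQ$ such nodes at each height. The expected number of particles is also at most $eQ$. An accurate query therefore takes expected time $\widetilde O(d(1+Q))$. A refresh at a model's own anchor needs no query.

### 7.3 Proof of Proposition 3

Call the process of Section 6, with exact refreshes, the *ideal run*. It is independent of the vectors $\xi_i$ and makes at most $T$ queries. With probability at least $9/10$, all of its queries are accurate.

Conditionally on the $\xi_i$, the implemented run has the same transition probabilities as the ideal run until the first inaccurate query. Couple the two runs so that they agree until then. By Lemma 7 and (2), the expected work before that query, or before termination if there is none, is
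$$\widetilde O(d)\cdot\Big(n+T+\frac\kappa T+\mathbb E\sum_tQ_t\Big)=\widetilde O\big(d(n+\sqrt{r\kappa})\big).$$

Abort and return $0$ if the work exceeds ten times this bound, or if the sampler meets an invalid probability. Each of the following events has probability at most $1/10$:

1. The ideal run contains an inaccurate query.
2. The time limit is exceeded before any inaccurate query.
3. The ideal run has $\widetilde P(\hat x)>\min\widetilde P+\Gamma/16$.

The last two bounds follow from Markov's inequality and Lemma 7. Outside these three events, Lemma 4(b) shows that the output has gap at most $7\Gamma/8$. This proves Proposition 3, and hence Theorem 1. ∎

## 8. Proof of Corollary 2

We return to the original scaling.

(a) The first inequality holds because $P$ is $\lambda$-strongly convex, $\mathcal D$ is $(\gamma/n)$-strongly concave, and $P^\star=\mathcal D(y^\star)$.

For the second, let $f(x)=\frac1n\sum_i\phi_i(a_i^Tx)$, which is $\kappa\lambda$-smooth. Let $v$ minimize $\langle\nabla f(x),\cdot\rangle+g$. The Fenchel equality gives
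$$P(x)-\mathcal D(y)=\langle\nabla f(x),x-v\rangle+g(x)-g(v).$$
For $s\in[0,1]$, smoothness of $f$ and strong convexity of $g$ give
$$P^\star\le P(x+s(v-x))\le P(x)-s\,(P(x)-\mathcal D(y))+\frac\lambda2\big(\kappa s^2-s(1-s)\big)\|v-x\|^2.$$
Take $s=1/(1+\kappa)$, which makes the last term vanish.

(b) Replace each $\phi_i$ by its Moreau envelope with parameter $\gamma=\epsilon/G^2$. The envelope is $(1/\gamma)$-smooth and lies between $\phi_i-\epsilon/2$ and $\phi_i$. Its value and derivative are computed from one proximal call. Apply Theorem 1 with accuracy $\epsilon/2$, noting that $\operatorname{tr}K\le G^2R_{\max}^2/(\lambda\epsilon)$. ∎
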